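\documentclass[10pt,a4paper]{article}
\usepackage{times,geometry,amsmath,amssymb,amsthm,titlesec,hyperref}
\titlelabel{\thetitle.\quad}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\KC}{K_{\mathbb{C}}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Scal}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\VolB}{Vol\mathbb{B}}
\DeclareMathOperator{\inj}{inj}

\title{Global Regularity of Codimension-One Collapsed Limit Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
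When Riemannian $n$-manifolds with a lower curvature bound collapse to a space of dimension $n-1$, their structure over the singular points of the limit was determined by Shioya and Yamaguchi for $n=3$, and by Yamaguchi for $n=4$. We treat all dimensions under a lower bound on the complex sectional curvature; a lower bound on the curvature operator suffices. We prove that the limit is a topological orbifold with boundary, that its interior is a smooth orbifold up to a locally bi-H\"older homeomorphism, and that the manifolds are Seifert fibred over the interior. In particular, the interior fixed points that arise under a lower sectional curvature bound cannot occur.

The proof runs the \emph{pyramid} Ricci flows of McLeod and Topping on the collapsing manifolds themselves, for times that decrease towards the boundary of the limit. No lower volume bound is assumed, either on the manifolds or on their local covers. We derive one for the covers, by showing that a flow which shrinks distances too quickly produces a nontrivial $1$-Lipschitz retraction of a blow-up, and that such a retraction requires a boundary.
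\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $(M_i,g_i,p_i)$ be complete pointed Riemannian $n$-manifolds with a common lower bound on their sectional curvatures. A subsequence converges in the pointed Gromov-Hausdorff sense to an Alexandrov space $(X,d,p)$ of dimension at most $n$, see \cite{BGP}. Two basic problems are to find how regular $X$ must be, and how $M_i$ is built over it. This paper concerns the first collapsed case, $\dim X=n-1$. We impose the lower bound on the \emph{complex} sectional curvature, writing $\KC\geq-\alpha$ if
\[
\Rm(v,w,\bar v,\bar w)\geq-\alpha|v\wedge w|^2\qquad\text{for all }v,w\in TM\otimes\mathbb{C}.
\]
This follows from the same lower bound on the curvature operator, and implies it for the sectional curvature. When $n=3$ the three conditions agree.

The noncollapsed theory is well developed. There, Ricci flow shows that the limit is locally bi-H\"older homeomorphic to a smooth manifold, even under weaker curvature conditions. This is due to Simon and Topping \cite{ST1,ST2}, Bamler, Cabezas-Rivas and Wilking \cite{BCRW}, Lai \cite{Lai}, Hochard \cite{Hoc,HocT}, and McLeod and Topping \cite{MT1,MT2}. At the other extreme, if one dimension collapses with a \emph{two-sided} curvature bound, then $X$ is an orbifold and $M_i$ is Seifert fibred over it \cite{Fuk88,Fuk90,CFG}. Extensions of that theory to lower Ricci bounds, such as \cite{HKRX,HW,Wang}, make assumptions that prevent the local covers of $M_i$ from collapsing.

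With only a lower sectional curvature bound, Yamaguchi's fibration theorem \cite{Yam91} applies where $X$ is sufficiently regular. The singular points were analysed for $n=3$ by Shioya and Yamaguchi \cite{SY}, and for $n=4$ by Yamaguchi \cite{Yam4}. In the latter case one finds a local circle action, which may have isolated fixed points over the interior of $X$. (For two-dimensional limits, Bru\`e and Deng \cite{BD} have recently obtained topological regularity from a lower Ricci bound alone.) For $n\geq5$ the problem has, to our knowledge, remained open even under a lower bound on the curvature operator. Collapse in that setting was studied by Lott \cite{Lott}, whose structure theory also assumes some control on the derivatives of curvature.

We solve the regularity problem under a lower bound on $\KC$, and the fibration problem away from $\partial X$. Throughout, the convergence is realised inside a single metric space, whose distance is also called $d$, and $X^\circ:=X\setminus\partial X$. A \emph{Seifert fibration} is a map locally modelled on the projection
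\[
(S^1\times D^{n-1})/\Z_m\longrightarrow D^{n-1}/\Z_m,
\]
where $\Z_m$ acts freely by rotations on the circle and orthogonally on the disc.

\begin{theorem}[\textbf{\emph{Codimension-one limit spaces are orbifolds}}]\label{main}
Let $n\geq3$, and let $(M_i,g_i,p_i)$ be complete pointed Riemannian $n$-manifolds with $\KC\geq-1$ that converge to a space $(X,d,p)$ of dimension $n-1$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(i)] $X^\circ$ has the structure of a smooth orbifold with cyclic local groups. For any smooth orbifold metric $h$, the identity $(X^\circ,d)\to(X^\circ,d_h)$ is locally bi-H\"older.
\item[(ii)] Every point of $\partial X$ has a neighbourhood homeomorphic to $[0,\infty)\times(\R^{n-2}/\Gamma)$ for a finite cyclic group $\Gamma\subset O(n-2)$.
\item[(iii)] For every open $\Om\Subset X^\circ$ and all large $i$, there are an open set $\Om_i\subset M_i$ and a Seifert fibration $f_i:\Om_i\to\Om$, with $\sup_x d(x,f_i(x))\to0$.
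\end{enumerate}
\end{theorem}

\noindent
Each hypothesis is needed.
\begin{itemize}
\item A sectional curvature bound is not enough. By \cite{Yam91}, the sphere $S^{2m}$ collapses along the suspended Hopf action to the suspension of $\mathbb{CP}^{m-1}$. Part (iii) then fails for $m\geq2$, and part (i) fails for $m\geq3$.
\item The codimension must be one. Flat quotients of $\mathbb{C}^3\times\R$ by screw motions converge to $\mathbb{C}^3/S^1$, which is not an orbifold.
\item The fibration need not extend over $\partial X$. Consider a flat torus times a convex surface that collapses to an interval.
\end{itemize}
We do not describe the part of $M_i$ lying over $\partial X$. When there is no boundary, however, we obtain a complete classification.

\begin{corollary}\label{closed}
For a closed manifold $M$ of dimension $n\geq3$, the following are equivalent.
\begin{enumerate}
\item[(a)] $M$ carries metrics with $\KC\geq-1$ that converge to a compact $(n-1)$-dimensional space without boundary.
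\item[(b)] $M$ carries metrics with $|\Rm|\leq1$ that converge to such a space.
\item[(c)] $M$ is Seifert fibred over an orbifold whose local groups contain no reflections.
\end{enumerate}
In that case the minimal volume, the Euler characteristic and the Pontryagin numbers of $M$ vanish.
\end{corollary}

\noindent
We would like to prove Theorem \ref{main} by smoothing $g_i$ with Ricci flow. A flow on all of $M_i$ for a uniform time is out of the question, because in the last example above the flow becomes extinct almost at once. Separate flows on larger and larger parts of the interior are not enough either, because the smooth structures they induce on $X^\circ$ need not be compatible.

McLeod and Topping \cite{MT1} met the same two difficulties at spatial infinity of a noncollapsed limit. Refining Hochard's partial flows \cite{Hoc}, they constructed a single flow whose lifetime and curvature estimates deteriorate from one region to the next in a controlled way. We transfer their idea to collapsed manifolds, with $\partial X$ acting as a second kind of infinity. Set
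\begin{equation}\label{levels}
M_{i,j}:=\{x\in M_i: d(x,p)<j,\ d(x,\partial X)>1/j\},
\end{equation}
and define $X_j\subset X$ by the same inequalities. The second inequality is void if $\partial X=\emptyset$.

\begin{theorem}[\textbf{\emph{Collapsed pyramid Ricci flows}}]\label{pyramid}
In the setting of Theorem \ref{main}, there are positive sequences $C_j$, $\alpha_j$ and $T_j$, with $T_j$ nonincreasing, for which the following is true. For every $k\in\N$ and all large $i$, there is a smooth Ricci flow $g_i(t)$ on
\[
\mathcal{D}_{i,k}:=\bigcup_{j=1}^k M_{i,j}\times[0,T_j],
\]
with $g_i(0)=g_i$ where defined, such that for each $j\leq k$ we have
\[
\KC\geq-\alpha_j\quad\text{and}\quad|\Rm|\leq C_j/t\qquad\text{on }M_{i,j}\times(0,T_j].
\]
\end{theorem}

\noindent
The pyramid construction consumes a lower volume bound, so we must find one. Following the notion of rewinding volume in \cite{HKRX}, call a pair $(x,r)$ \emph{$v$-unwrapped} if $\VolB(\tilde x,r)\geq vr^n$, where $\tilde x$ is a lift of $x$ to the universal cover of $\B(x,2r)$. It is enough to verify this inequality in some cover. If $\KC\geq-1$ and $r\leq1$, then Bishop-Gromov gives $c_n>0$ such that, in the same cover,
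\begin{equation}\label{BG}
\VolB(\tilde y,s)\geq c_nvs^n\qquad\text{whenever }d(\tilde x,\tilde y)\leq r/4\text{ and }s\leq r.
\end{equation}

\begin{theorem}[\textbf{\emph{Local covers do not collapse}}]\label{unwrap}
In the setting of Theorem \ref{main}, for each $j$ there are $v_j>0$ and $\rho_j\in(0,1]$ such that, for all large $i$, the pair $(x,\rho_j)$ is $v_j$-unwrapped for every $x\in M_{i,j}$.
\end{theorem}

\noindent
This is the main new step. The obstacle is a region in which the collapsing circle shrinks to a point, as it does at the centre of the Taub-NUT metric. Under Ricci flow such a region keeps curvature much larger than $1/t$, and the Harnack inequality then forces distances to shrink by much more than $\sqrt t$. Now send each point to the centre, at the initial time, of its conjugate heat kernel. At the scale of the distance loss, this map becomes a $1$-Lipschitz retraction onto a proper subset. A half-space admits such retractions, but we show that the blow-ups at interior points of $X$ do not.

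Section \ref{s:ext} contains a version of the pyramid extension lemma of \cite{MT1} for local covers. Sections \ref{s:blow} and \ref{s:flow} study the blow-ups and the flows that emerge from them. The results above are proved in Sections \ref{s:unwrap}--\ref{s:main}. The results quoted from other papers are collected in the appendices.

\section{The Pyramid Extension Lemma on Local Covers}\label{s:ext}

For a Ricci flow on a possibly incomplete manifold $W$, write
\[
W^s:=\{x\in W:\B_{g(0)}(x,s)\Subset W\},
\]
so that $W^{s+s'}\subset(W^s)^{s'}$. Let $\ell\geq0$ be the least function with $\KC\geq-\ell$. We call the flow \emph{$c$-controlled} if, for $t>0$, we have $|\Rm|\leq c/t$ and
\[
\VolB_{g(t)}(x,s)\geq s^n/c\qquad\text{whenever }s\leq\sqrt t\text{ and }\B_{g(t)}(x,s)\Subset W.
\]
As in \cite{ST2,MT1}, everything rests on the fact that the constant $C$ in the next lemma does not depend on $c$.

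\begin{lemma}\label{improve}
Given $n$ and $v>0$ there is $C\geq1$, and given also $c\geq1$ there are $\sigma,L>0$, with the following property. Let $r\in(0,1]$, and let $g(t)$ be a Ricci flow on $W\times[0,T]$. Assume that $g(0)$ has $\KC\geq-1$, and that $\VolB_{g(0)}(x,s)\geq vs^n$ for $s\leq r$ and $x\in W^s$. Assume also that either
\begin{enumerate}
\item[(a)] the flow is $c$-controlled, or
\item[(b)] $|\Rm|\leq c/t$ and $\KC\geq-c$.
\end{enumerate}
Then on $W^r\times[0,\min\{T,\sigma r^2\}]$ the flow is $C$-controlled and has $\KC\geq-Lr^{-2}$.
\end{lemma}

\begin{proof}
For suitable $L\geq16$ and $\sigma$, we have $\ell\leq Lr^{-2}$ on $W^{r/2}$ for $t\leq\sigma r^2$. In case (b) this is assumed. In case (a) it follows from Lemma \ref{lower} with $\varphi=\ell$.

Let $x\in W^r$ and $r':=r/\sqrt L$. After reducing $\sigma$, Lemma \ref{dist} gives $\B_{g(t)}(x,r')\Subset W^{r/2}$ for these times. Rescale so that $r'=1$. Then Lemma \ref{decay} applies with constants depending only on $n$ and $v$, and a last reduction of $\sigma$ finishes the proof.
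\end{proof}

\begin{lemma}[\textbf{\emph{Pyramid extension lemma on local covers}}]\label{PEL}
Given $n$, $v>0$ and $\rho\in(0,1]$, there are positive constants $C,\alpha,S,\eta_0,\eta_1,\ldots$ with the following properties. Let $(M^n,g_0)$ be complete with $\KC\geq-1$. Let $\Om\subset M$ be bounded and open, with $(x,\rho)$ being $v$-unwrapped for all $x\in\Om$.
\begin{enumerate}
\item[(i)] There is a Ricci flow $g(t)$ on $\Om^\rho\times[0,S]$, starting at $g_0$, with $|\Rm|\leq C/t$ and $\KC\geq-\alpha$.
\item[(ii)] For each $c_0\geq1$ there is $\tilde S=\tilde S(n,v,\rho,c_0)>0$ as follows. Suppose $\tilde g(t)$ is a Ricci flow on $\Om\times[0,T]$, starting at $g_0$, with $|\Rm|\leq c_0/t$ and $\KC\geq-c_0$. Then $g(t)$ can be chosen to agree with $\tilde g(t)$ for $t\leq\min\{T,S,\tilde S\}$.
\item[(iii)] If $g_0$ has $\KC\geq-\eta_m$, then $\KC\geq-2^{-m}\alpha$ on $\Om^{(m+1)\rho}\times[0,S]$.
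\end{enumerate}
\end{lemma}

\begin{proof}
We use the restarting scheme of \cite{Hoc,ST2}. Each restart takes place in $M$, while each estimate is made in the covers.

For $x\in\Om$, take the preimage of $\B(x,\rho/4)\cap\Om$ in the universal cover of $\B(x,2\rho)$. Let $\hat\Om$ be the disjoint union of all these preimages, with projection $\pi:\hat\Om\to\Om$. Then
\begin{equation}\label{proj}
\pi(\hat\Om^s)=\Om^s\qquad\text{for }s<\rho/4.
\end{equation}
By \eqref{BG}, the volume hypothesis of Lemma \ref{improve} holds on $\hat\Om$ with constant $c_nv$, for every $r\leq\rho$. Let $C$ be the resulting constant from that lemma, and put $r_0:=\rho/16$.

If no flow $\tilde g(t)$ is given, Lemma \ref{HS} supplies one, for some $T$ and $c_0$. By case (b) of Lemma \ref{improve}, the lift of $\tilde g(t)$ is $C$-controlled on $\hat\Om^{s_0}\times[0,t_0]$, where $s_0:=r_0$ and $t_0:=\min\{T,\tilde S\}$, and $\tilde S$ has the stated dependence.

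Suppose inductively that the flow has been extended to $\Om^{s_k}\times[0,t_k]$, with its lift $C$-controlled on $\hat\Om^{s_k}$. By \eqref{proj} we have $|\Rm|\leq C/t$ on $\Om^{s_k}$. Apply Lemma \ref{HS} to $(\Om^{s_k},g(t_k))$ with $r=\sqrt{t_k/C}$. In view of Lemma \ref{dist}, this extends the flow to
\[
\Om^{s_k+b\sqrt{t_k}}\times[0,t_{k+1}],\qquad t_{k+1}:=(1+a/C)t_k,
\]
where $a=a(n)\leq1$ and $b=b(n,C)$.

On $[t_k,t_{k+1}]$ the curvature is at most $\Lambda C/t_k$, so the metrics are bi-Lipschitz to $g(t_k)$ with a constant depending only on $n$. The lifted extension is therefore $c_1$-controlled for some $c_1=c_1(n,C)$. Apply case (a) of Lemma \ref{improve} with $c=c_1$ and $r=\sqrt{t_{k+1}/\sigma}$. It shows that the lift is $C$-controlled on $\hat\Om^{s_{k+1}}\times[0,t_{k+1}]$, where
\[
s_{k+1}:=s_k+b'\sqrt{t_k},\qquad b'=b'(n,v).
\]

The times $t_k$ grow geometrically, so $s_k\leq r_0+b''\sqrt{t_k}$ with $b''=b''(n,v)$. Choose $S$ so that $b''\sqrt{2S}\leq r_0$. The induction then continues, with $s_k\leq2r_0$, until $t_k\geq S$. We obtain a flow on $\Om^{2r_0}\times[0,S]$ whose lift to $\hat\Om^{2r_0}$ is $C$-controlled. After reducing $S$, one more application of Lemma \ref{improve} with $r=r_0$ gives $\KC\geq-\alpha$ on $\Om^{3r_0}\supset\Om^\rho$. None of $C$, $\alpha$ and $S$ depends on $c_0$ or $T$. This proves (i) and (ii).

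For (iii), let $L,\sigma$ be the constants of Lemma \ref{lower} for $c=\max\{C,K_n\}$. Reduce $S$ so that
\[
\alpha S\leq1,\qquad S\leq\sigma r_0^2,\qquad LS\leq r_0^2/2.
\]
The case $m=0$ holds with $\eta_0=1$. Suppose that $\ell\leq\lambda:=2^{-m}\alpha$ on $\Om^{(m+1)\rho}\times[0,S]$, and set $\eta_{m+1}:=\min\{\eta_m,\lambda Sr_0^{-2}\}$. Any $x\in\Om^{(m+2)\rho}$ has a lift $\hat x\in\hat\Om^{3r_0}$. On $\B_{g_0}(\hat x,r_0)$, the function $\varphi:=\ell/(\lambda S)$ is at most $1/t$, and is initially at most $r_0^{-2}$. Since $\lambda S\leq1$, it also satisfies the differential inequality of Lemma \ref{lower}. Hence $\ell(x,t)\leq\lambda SLr_0^{-2}\leq\lambda/2$.
\end{proof}

\section{Blow-ups at Interior Points}\label{s:blow}

We work in the setting of Theorem \ref{main}. Fix $q\in X^\circ$, and $\delta\in(0,\frac14]$ with $d(q,\partial X)>4\delta$. Let $\cB$ be the set of all pointed limits, along subsequences, of
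\[
(M_i,r_i^{-2}g_i,x_i),\qquad r_i\to0,\qquad\limsup d(x_i,q)\leq\delta.
\]
Its members are complete Alexandrov spaces of nonnegative curvature and dimension at most $n$. The set $\cB$ is invariant under rescaling and under change of base point, and a diagonal argument shows that it is compact. In particular, it contains the asymptotic cone of each of its members.

Call a metric space \emph{$(k,w)$-thick} if, for all $r>0$ and $\ep\in(0,1]$, each closed ball of radius $r$ contains at least $w\ep^{-k}$ points at mutual distances at least $\ep r$. This property passes to pointed limits, and it forces an Alexandrov space to have dimension at least $k$.

\begin{lemma}\label{blow}
There is $w\in(0,1]$ such that every $Y\in\cB$ is $(n-1,w)$-thick. If $\dim Y=n-1$, then $\partial Y=\emptyset$, and every bounded subset of $Y$ lies in a bounded contractible open set.
\end{lemma}

\begin{proof}
For each $\ep\in(0,1]$, the ball $\B(q,\delta)\subset X$ contains an $\ep$-separated set with at least $c\ep^{1-n}$ points, where $c>0$ is independent of $\ep$. Approximate this set in $M_i$. Move each of its points along a minimising geodesic towards $x_i$, until its distance to $x_i$ has been multiplied by $\lambda\in(0,1)$. By Toponogov's theorem, the new points are $\lambda\ep/2$-separated for large $i$. Taking $\lambda=r_ir/(3\delta)$ and passing to the limit gives the thickness condition at the base point. By change of base point it holds everywhere.

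Suppose that $\dim Y=n-1$ and $\partial Y\neq\emptyset$. We may assume that $x_i$ converges to a point of $\partial Y$. Let $\mathcal K$ be the compact set of all subsequential limits of $(M_i,s_i^{-2}g_i,x_i)$ with $r_i\leq s_i\leq\delta$. These limits have dimension at least $n-1$, as each lies in $\cB$ or is a rescaling of $X$. The volume ratios at $x_i$ tend to zero at scale $r_i$, and hence at scale $s_i$ by Bishop-Gromov. So every member of $\mathcal K$ has dimension exactly $n-1$.

By Theorem \ref{stab}(a), the function
\[
\theta(Y',y'):=\min\{1,d(y',\partial Y')\}
\]
is continuous on $\mathcal K$. Extend it continuously to the metrisable space of pointed proper length spaces, and put $\theta_i(s):=\theta(M_i,s^{-2}g_i,x_i)$. Then $\theta_i$ is continuous, $\theta_i(r_i)\to0$, and $\theta_i\to1$ uniformly on $[\delta/2,\delta]$.

Let $s_i$ be the largest $s\leq\delta$ with $\theta_i(s)=\frac12$. For large $i$ we have $r_i<s_i<\delta/2$, so $\theta_i(2s_i)>\frac12$. But a limit $(Y',y')$ at scale $s_i$ has $d(y',\partial Y')=\frac12$, which forces $\theta_i(2s_i)\to\frac14$. This contradiction shows that $\partial Y=\emptyset$.

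Finally, the asymptotic cone of $Y$ also has dimension $n-1$. Applying Theorem \ref{stab}(a) to the blow-downs of $Y$, we find arbitrarily large open subsets of $Y$ that are homeomorphic to the unit ball about the vertex of this cone. They are contractible.
\end{proof}

\begin{lemma}[\textbf{\emph{No short retractions}}]\label{retract}
Let $Y\in\cB$ have dimension $n-1$. If $z:Y\to Y$ is $1$-Lipschitz, $z\circ z=z$ and $\sup_y d(y,z(y))<\infty$, then $z$ is the identity.
\end{lemma}

\begin{proof}
The image $Y'$ of $z$ is closed. A minimising geodesic between two points of $Y'$ is sent by $z$ to a minimising geodesic inside $Y'$. Thus $Y'$, with the restricted distance, is an Alexandrov space of nonnegative curvature.

Because $z$ has bounded displacement, $Y'$ and $Y$ have the same asymptotic cone. By Lemma \ref{blow}, this cone has dimension $n-1$ and no boundary. Hence $\dim Y'=n-1$. Also $\partial Y'=\emptyset$, since otherwise we could blow $Y'$ down at a boundary point and contradict Theorem \ref{stab}(a).

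It remains to see that a closed, isometrically embedded Alexandrov subspace $Y'\subset Y$ of full dimension and without boundary equals $Y$. This holds in any Alexandrov space, by induction on the dimension. It is clear in dimension one. In general, suppose that $y\notin Y'$, and let $y'\in Y'$ be nearest to $y$. The inductive hypothesis gives $\Sigma_{y'}Y'=\Sigma_{y'}Y$ for the spaces of directions. But a direction from $y'$ to $y$ makes an angle of at least $\pi/2$ with all of $\Sigma_{y'}Y'$, a contradiction.
\end{proof}

\section{Ricci Flows Emerging from a Blow-up}\label{s:flow}

We say that a complete Ricci flow $(N^n,g(t))$, $t\in(0,S]$, \emph{emerges from $\cB$} if
\begin{itemize}
\item $\KC\geq0$, and $|\Rm|\leq c/t$ for some $c<\infty$;
\item the distances $d_t:=d_{g(t)}$ converge as $t\downarrow0$ to a distance $d_0$ with $(N,d_0)\in\cB$.
\end{itemize}
By Lemma \ref{dist}, we then have $d_0-\beta\sqrt{ct}\leq d_t\leq d_0$. The point of the next result is that $v_*$ is independent of $c$.

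\begin{theorem}[\textbf{\emph{Uniform volume growth}}]\label{growth}
There is $v_*=v_*(\cB)>0$ such that for every flow emerging from $\cB$, and at every positive time, all balls of radius $r>0$ in the universal cover $\tilde N$ have volume at least $v_*r^n$.
\end{theorem}

\begin{proof}
\emph{Step 1: the flow exists for all time.} This step follows an argument of Cabezas-Rivas and Wilking \cite{CRW}. Extend the flow to the maximal interval $(0,T)$ on which its curvature is bounded on compact subintervals. The condition $\KC\geq0$ is preserved.

Fix $t_0\in(0,S)$. By Theorem \ref{nonneg}(a), $g(t_0)$ has positive injectivity radius. Also $(N,d_0)$ is $(n-1,w)$-thick and $d_0-d_{t_0}$ is bounded. Packing disjoint unit balls, we find $a>0$, depending on the flow, such that
\begin{equation}\label{vg}
\VolB_{g(t_0)}(x,r)\geq ar^{n-1}\qquad\text{for all }x\in N\text{ and }r\geq1/a.
\end{equation}
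For $t\geq t_0$, the fixed set $\B_{g(t_0)}(x,r)$ lies in $\B_{g(t)}(x,r)$. By Theorem \ref{nonneg}(c), its volume decreases at a rate of at most $C(n)r^{n-2}$. Thus
\[
\VolB_{g(t)}(x,r)\geq ar^{n-1}-C(n)r^{n-2}t.
\]
If $T$ were finite, a large fixed $r$ would give a uniform lower volume bound on $N\times[t_0,T)$. Lemma \ref{decay}, started shortly before $T$, would then bound the curvature up to time $T$. Hence $T=\infty$.

\smallskip\noindent
\emph{Step 2: an approximate retraction.} For $0<s<t$, let $\nu_{x,t;s}=u(\cdot,s)\,dV_{g(s)}$ be the conjugate heat kernel measure based at $(x,t)$. Since $g(s)\geq g(t)$, the function $f:=d_t(x,\cdot)$ is $1$-Lipschitz for $g(s)$. Using Lemma \ref{heat}(c) and $\Sc\geq0$, we obtain
\[
\Big|\frac{d}{ds}\int f\,d\nu_{x,t;s}\Big|=\Big|\int\langle\nabla f,\nabla u\rangle\,dV_{g(s)}\Big|
\leq\Big(\int|\nabla\log u|^2\,d\nu_{x,t;s}\Big)^{1/2}\leq\sqrt{\frac{n}{2(t-s)}}.
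\]
The integration by parts is justified by the Gaussian decay of $u$. Integrating in $s$ gives
\begin{equation}\label{near}
\int d_t(x,\cdot)\,d\nu_{x,t;s}\leq\sqrt{2n(t-s)}.
\end{equation}

Given $t$, fix $s\in(0,t)$ so small that $d_0\leq d_s+\sqrt t$. For each $x$, let $z(x)$ be a centre of $\nu_{x,t;s}$ as in Lemma \ref{heat}(b). Parts (a) and (b) of that lemma, together with \eqref{near} and $d_t\leq d_s$, give
\begin{equation}\label{z1}
d_0(z(x),z(y))\leq d_t(x,y)+H\sqrt t,\qquad d_t(x,z(x))\leq H\sqrt t,
\end{equation}
where $H=H(n)$. It follows that
\begin{equation}\label{z2}
d_0(z(x),z(y))\leq d_0(x,y)+H\sqrt t,\qquad d_0\big(z(z(x)),z(x)\big)\leq2H\sqrt t.
\end{equation}
Put $D:=\sup(d_0-d_t)$, which is finite by Lemma \ref{dist}, and $E:=\sup_xd_0(x,z(x))$. From \eqref{z1},
\begin{equation}\label{DE}
E\leq D+H\sqrt t<\infty,\qquad D\leq2E+H\sqrt t.
\end{equation}

\smallskip\noindent
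\emph{Step 3: there is $A=A(\cB)$ such that $d_0\leq d_t+A\sqrt t$ for all $t>0$.} Suppose not. Then there are flows $N_j$ emerging from $\cB$, and times $t_j$, with $D_j/\sqrt{t_j}\to\infty$. Take $s_j$, $z_j$ and $E_j$ as in Step 2. By \eqref{DE} we have $E_j/\sqrt{t_j}\to\infty$.

Rescale so that $E_j=1$, and hence $t_j\to0$. Choose $x_j$ with $d_0(x_j,z_j(x_j))\geq\frac12$. Along a subsequence, $(N_j,d_0,x_j)$ converges to some $(Y,y)\in\cB$.

Suppose that $\dim Y=n-1$. By \eqref{z2} and Arzel\`a-Ascoli, the maps $z_j$ subconverge to a $1$-Lipschitz map $z:Y\to Y$ with $z\circ z=z$. It moves each point by at most $1$, and it moves $y$ by at least $\frac12$. This contradicts Lemma \ref{retract}.

Suppose that $\dim Y=n$. The manifolds $(N_j,g(s_j),x_j)$ also converge to $Y$, so their unit balls centred in $\B_{g(s_j)}(x_j,1)$ have volumes bounded below independently of $j$. Lemma \ref{decay} gives $|\Rm|\leq C/(t-s_j)$ on that ball for $t\in(s_j,t_j]$, with $C$ independent of $j$. By Lemma \ref{dist},
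\[
\B_{g(t_j)}(x_j,\tfrac14)\subset\B_{g(s_j)}(x_j,\tfrac13)
\]
for large $j$. The ball on the left contains $z_j(x_j)$, by \eqref{z1}. So $d_0(x_j,z_j(x_j))\leq\frac13+\sqrt{t_j}$, which is again a contradiction.

\smallskip\noindent
\emph{Step 4: a uniform curvature estimate.} Fix $(x,t)$ and let $\nu:=\nu_{x,3t;2t}$. Lemma \ref{heat}(c) and \eqref{near} give
\[
\int\Sc(\cdot,2t)\,d\nu\leq\frac n{2t},\qquad\int d_{3t}(x,\cdot)\,d\nu\leq\sqrt{2nt}.
\]
By Markov's inequality, some point $y$ has both $\Sc(y,2t)\leq2n/t$ and $d_{3t}(x,y)\leq4\sqrt{2nt}$. By Step 3,
\[
d_t(x,y)\leq d_0(x,y)\leq A'\sqrt t,\qquad A':=4\sqrt{2n}+\sqrt3A.
\]
The Harnack inequality of Lemma \ref{harnack} now gives $\Sc(x,t)\leq4ne^{A'^2/2}/t$. Since the curvature is nonnegative, we conclude that
\begin{equation}\label{III}
|\Rm|\leq C_*/t\quad\text{on }N\times(0,\infty),\qquad C_*=C_*(\cB).
\end{equation}

\smallskip\noindent
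\emph{Step 5: the universal cover.} By Theorem \ref{nonneg}(b), $(\tilde N,g(t_0))$ is the product of a compact simply connected manifold $\Sigma$ with a manifold diffeomorphic to Euclidean space. The bound \eqref{vg} also holds on $\tilde N$, so $\dim\Sigma\leq1$, and $\Sigma$ is a point. Thus $\tilde N$ is contractible, and its soul is a point at every time.

Theorem \ref{nonneg}(a) and \eqref{III} now give $\inj(\tilde N,g(t))\geq\kappa\sqrt t$. After reducing $\kappa=\kappa(\cB)>0$, we also have $\VolB_{g(t)}(\tilde x,\sqrt t)\geq\kappa t^{n/2}$. For $0<s<t$ we have $dV_{g(s)}\geq dV_{g(t)}$, so Lemma \ref{dist} yields
\[
\VolB_{g(s)}\big(\tilde x,(1+\beta\sqrt{C_*})\sqrt t\big)\geq\kappa t^{n/2}.
\]
Let $t\to\infty$ and apply Bishop-Gromov. The theorem follows with $v_*=\kappa(1+\beta\sqrt{C_*})^{-n}$.
\end{proof}

\section{Noncollapsing of Local Covers - Proof of Theorem \ref{unwrap}}\label{s:unwrap}

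\begin{proof}[Proof of Theorem \ref{unwrap}]
Take $q$, $\delta$, $\cB$ and $w$ as in Section \ref{s:blow}. By compactness and \eqref{BG}, it suffices to find $v,\rho>0$ such that, for large $i$, the pair $(x,\rho)$ is $v$-unwrapped for all $x\in M_i$ with $d(x,q)<\delta/2$.

Consider the pointed, nonnegatively curved, $(n,2^{-n}w)$-thick Alexandrov spaces of dimension at most $n$. They form a compact set, and all have dimension $n$. By continuity of volume, their unit balls have volume at least some $v'=v'(n,w)>0$. We fix
\[
v:=\min\{v'/2,\ 2^{-n-2}v_*,\ \omega_n/2\},
\]
where $\omega_n$ is the volume of the Euclidean unit ball.

Call $(x,r)$ \emph{bad} if $d(x,q)<\delta$, $r\leq1$, and $(x,r)$ is not $v$-unwrapped. Let $\mu_i$ be the infimum of $r/(\delta-d(x,q))$ over the bad pairs in $M_i$. It is positive because $M_i$ is smooth. If no suitable $\rho$ exists, then $\mu_i\to0$ along a subsequence. Choose bad pairs $(y_i,r_i)$ for which the ratio is at most $2\mu_i$, and set
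\[
A_i:=\frac{\delta-d(y_i,q)}{2r_i}\to\infty.
\]
No pair $(y,r_i/4)$ with $d(y,y_i)<A_ir_i$ is bad, since its ratio is less than $\mu_i$.

Replace $g_i$ by $r_i^{-2}g_i$. We then have:
\begin{itemize}
\item $\KC\geq-r_i^2\to0$;
\item $(y,\frac14)$ is $v$-unwrapped for all $y\in\B(y_i,A_i)$;
\item $(y_i,1)$ is not $v$-unwrapped;
\item along a subsequence, $(M_i,g_i,y_i)$ converges to some $(Y,y_\infty)\in\cB$.
\end{itemize}
Lemma \ref{PEL} gives Ricci flows $g_i(t)$ on $\B(y_i,A_i-1)\times[0,S]$ with $|\Rm|\leq C/t$ and $\KC\geq-\alpha$. By part (iii) of that lemma, $\ell\to0$ uniformly on $\B(y_i,R)\times[0,S]$ for each $R$. We will contradict the third item above.

\smallskip\noindent
\emph{Case 1: $\dim Y=n$.} Lemma \ref{decay} bounds the injectivity radius at $y_i$ from below at some fixed positive time. By Hamilton's compactness theorem, a subsequence of the flows converges to a complete flow $(N,g(t))$, $t\in(0,S]$, with $\KC\geq0$ and $|\Rm|\leq C/t$. By Lemma \ref{dist}, its distances converge as $t\downarrow0$ to a distance making $N$ isometric to $Y$. So this flow emerges from $\cB$.

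The convergence provides embeddings of large bounded subsets of $N$ into $M_i$, whose images contain $\B_{g_i}(y_i,3)$. Use them to transfer the covering $\tilde N\to N$ to a covering of this ball, and lift the flow $g_i(t)$.

Fix $s\in(0,S]$ so small that $\beta\sqrt{Cs}<\frac12$ and $dV_{g_i(s)}\leq2\,dV_{g_i}$. For large $i$, Lemma \ref{dist} and Theorem \ref{growth} give, in the cover,
\[
\VolB_{g_i}(\tilde y_i,1)\geq\tfrac12\VolB_{g_i(s)}(\tilde y_i,\tfrac12)\geq2^{-n-2}v_*\geq v.
\]
So $(y_i,1)$ is $v$-unwrapped, a contradiction.

\smallskip\noindent
\emph{Case 2: $\dim Y=n-1$.} Given $R$, Lemma \ref{blow} provides a bounded contractible open set $\Om\supset\B(y_\infty,R+1)$. For large $i$, Lemma \ref{compact} gives Seifert fibrations $f_i:\Om_i\to\Om$ with $\B(y_i,R)\Subset\Om_i$.

From the local model, $R^1(f_i)_*\Q$ is a local system of rank one on $\Om$. It is trivial because $\Om$ is contractible. The Leray spectral sequence gives an exact sequence
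\[
H^1(\Om_i;\Q)\longrightarrow H^0\big(\Om;R^1(f_i)_*\Q\big)\longrightarrow H^2(\Om;\Q)=0.
\]
Hence some class in $H^1(\Om_i;\Q)$ is nonzero on every fibre. Every fibre therefore lifts to properly embedded lines in the universal cover $\tilde\Om_i$.

Let $R=R_i\to\infty$ slowly. A subsequence of $(\tilde\Om_i,g_i,\tilde y_i)$ converges to a complete nonnegatively curved Alexandrov space $\tilde Y$ of dimension at most $n$. We claim that $\tilde Y$ is $(n,2^{-n}w)$-thick.

Fix a point of $\tilde Y$, a radius $r$, and $\ep\leq\frac12$; larger $\ep$ are trivial. About the projection of that point to $Y$, the closed ball of radius $r/2$ contains at least $w(2\ep)^{1-n}$ points at mutual distances at least $\ep r$. The fibres over these points are at mutual distances at least $\ep r-o(1)$. Each of them has a lift passing within $r/2+o(1)$ of the chosen centre.

This lift leaves every ball of fixed radius. It therefore contains points at each of the distances $0,\ep r,2\ep r,\ldots\leq r/2$ from its point nearest the centre. There are at least $1/(2\ep)$ of these, and they are $\ep r$-separated. Passing to the limit proves the claim.

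It follows that $\liminf\VolB(\tilde y_i,1)\geq v'>v$ in $\tilde\Om_i$. So $(y_i,1)$ is $v$-unwrapped for large $i$, which is the final contradiction.
\end{proof}

\section{Pyramid Ricci Flow Construction - Proof of Theorem \ref{pyramid}}\label{s:pyr}

\begin{proof}[Proof of Theorem \ref{pyramid}]
The order in which the constants are chosen is taken from \cite{MT1}. By Theorem \ref{unwrap} and \eqref{BG}, we can choose $v_j>0$ and $0<\rho_j<\frac1{j(j+1)}$ so that, for large $i$, the pair $(x,\rho_j)$ is $v_j$-unwrapped for all $x\in M_{i,j+1}$. By \eqref{levels}, $M_{i,j}\subset(M_{i,j+1})^{\rho_j}$.

Let $C_j,\alpha_j,S_j$ be the constants of Lemma \ref{PEL} for $v_j$ and $\rho_j$. Once all of these are fixed, let $\tilde S_j$ be the constant in part (ii) of that lemma for $c_0=\max\{1,C_{j+1},\alpha_{j+1}\}$. Define
\[
T_1:=S_1,\qquad T_{j+1}:=\min\{T_j,S_{j+1},\tilde S_j\}.
\]

Fix $k$ and take $i$ large. Part (i) of Lemma \ref{PEL}, with $\Om=M_{i,k+1}$, gives a flow on $M_{i,k}\times[0,T_k]$. Suppose the flow has been built on the levels $j+1,\ldots,k$. Apply part (ii) to its restriction to $M_{i,j+1}\times[0,T_{j+1}]$. Since $T_{j+1}\leq\min\{S_j,\tilde S_j\}$, the resulting flow on $M_{i,j}\times[0,T_j]$ agrees with the previous one wherever both are defined. It satisfies the estimates with constants $C_j$ and $\alpha_j$. Continue down to $j=1$.
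\end{proof}

\section{The Orbifold Structure - Proof of Theorem \ref{main}}\label{s:main}

\begin{proof}[Proof of parts (i) and (iii)]
Take the flows of Theorem \ref{pyramid} with $k=k(i)\to\infty$. For each $j$, apply Lemma \ref{compact} to their restrictions to $M_{i,j+1}\times[0,T_{j+1}]$, with $W=X_j$, and pass to a diagonal subsequence. This gives each $X_j$ a smooth orbifold structure with cyclic local groups. It also gives smooth metrics $h_j(t)$, $t\in(0,\tau_j]$, each locally bi-H\"older to $d$.

Let $j<j'$ and $t\leq\min\{\tau_j,\tau_{j'}\}$. Near any point of $X_j$, the distances of $h_j(t)$ and $h_{j'}(t)$ are limits of the same functions $d_{g_i(t)}$, so they coincide. This is where we need a single pyramid flow rather than separate local flows. A local isometry between the metric spaces underlying two Riemannian orbifolds lifts to smooth isometries of their charts \cite{Lange}. So the atlases of the $X_j$ are compatible, and they define a smooth orbifold structure on $X^\circ$.

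Any smooth orbifold metric is locally bi-Lipschitz to $h_j(\tau_j)$ on $X_j$, which proves (i). Any $\Om\Subset X^\circ$ is compactly contained in some $X_j$, so (iii) also follows from Lemma \ref{compact}.
\end{proof}

\begin{proof}[Proof of part (ii)]
Let $x\in\partial X$. By Theorem \ref{stab}(b) and (c), a neighbourhood of $x$ is homeomorphic to $[0,\infty)\times Z$. Here $Z$ is a metric cone with vertex $o$ and without boundary, the point $x$ corresponds to $(0,o)$, and $Y:=\R\times Z$ is a tangent cone of the tangent cone of $X$ at $x$. It suffices to show that $Z$ is homeomorphic to an orbifold with cyclic local groups.

After rescaling the $M_i$, moving their base points and passing to a subsequence, we may assume that they converge to $Y$, with lower bounds on $\KC$ tending to zero. Apply Theorem \ref{unwrap} near the vertex. Since $Y$ is a cone, we can magnify by further factors that tend slowly to infinity without changing the limit. By \eqref{BG}, there is then $v>0$ such that $(y,1)$ is $v$-unwrapped for all $y$ in balls whose radii tend to infinity.

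Lemmas \ref{PEL}, \ref{dist} and \ref{compact} now give complete orbifold metrics $h(t)$ on $Y$, for $t\in(0,\tau]$, with
\begin{equation}\label{dd}
d-\beta\sqrt{Ct}\leq d_{h(t)}\leq d.
\end{equation}
Locally they are quotients of $n$-dimensional Ricci flows $\hat g(t)$ with $\KC\geq0$.

Let $b:Y\to\R$ be the projection, and define
\[
b^\pm(y):=\lim_{s\to\infty}\big[s-d_{h(\tau)}\big(y,(\pm s,o)\big)\big].
\]
By \eqref{dd}, the bracket is nondecreasing in $s$, the limit exists, and $b^\pm\mp b$ is bounded. The lifts of $b^\pm$ to the local models $\hat g(\tau)$ are convex. Indeed, they are limits of lifts of functions $\mathrm{const}-d_{g_i(\tau)}(\cdot,q_i)$, with $q_i$ going slowly to infinity, and Hessian comparison applies to these.

So $b^++b^-$ is bounded and convex along every complete orbifold geodesic, and is therefore constant. Hence the lift of $b^+$ is affine, which means that it is smooth and has a parallel gradient $V$. The function $b^+$ is $1$-Lipschitz for $h(\tau)$ and differs from $b$ by a bounded amount, so \eqref{dd} gives $|V|=1$.

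As $V$ is parallel, it lies in the kernel of $\Ric_{\hat g(\tau)}$. By Lemma \ref{harnack}, it lies in the kernel of $\Ric_{\hat g(t)}$ for all $t\leq\tau$, so $\hat g(t)(V,\cdot)$ is independent of $t$. Thus $b^+$ has the same unit gradient field for every $h(t)$. Its integral curves are lines for each $d_{h(t)}$, and hence for $d$.

Along such a line $b$ is affine and $b-b^+$ is bounded, so the line has the form $\R\times\{\zeta\}$. It follows that $b^+(s,\zeta)=s+b^+(0,\zeta)$. The level set $\{b^+=0\}$ therefore projects homeomorphically onto $Z$. It is a regular level set of a smooth function, and so it is an orbifold with cyclic local groups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Theorem \ref{main}(iii), with $\Om=X$, shows that (a) implies (c); a reflection in a local group would create boundary. If (c) holds, then shrinking the fibres in a locally circle-invariant metric collapses $M$ to the base with bounded curvature \cite{CG}, which gives (b) after rescaling. A further rescaling shows that (b) implies (a). The last assertion follows from (b) and Chern-Weil theory.
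\end{proof}

\appendix

\section{Appendix - Results on Ricci Flow}

The flows in this appendix are $n$-dimensional, and are not assumed complete unless we say so. The first lemma extends a three-dimensional estimate of Simon and Topping \cite{ST1}. We have applied Bishop-Gromov to its volume conclusion.

\begin{lemma}[{Curvature decay; \cite[Lemma 3.4]{Lai}}]\label{decay}
Given $n$ and $v>0$, there are $C,\sigma>0$ as follows. Let $g(t)$ be a Ricci flow on $W\times[0,T]$ with $\KC\geq-1$. Suppose that $\B_{g(t)}(x,1)\Subset W$ for all $t$, and that $\VolB_{g(0)}(x,1)\geq v$. Then for $0<t\leq\min\{T,\sigma\}$ and $s\leq1$,
\[
|\Rm|(x,t)\leq C/t\qquad\text{and}\qquad\VolB_{g(t)}(x,s)\geq s^n/C.
\]
\end{lemma}

The next result is Hochard's localisation \cite{HocT} of the maximum principle of \cite{BCRW}, in the form given by Lee and Tam. Their hypothesis on the injectivity radius follows from our volume hypothesis by the Cheeger-Gromov-Taylor estimate.

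\begin{lemma}[{Lower bounds persist; \cite[Theorem 1.2]{LTam}}]\label{lower}
Given $n$ and $c\geq1$, there are $L,\sigma>0$ as follows. Let $g(t)$ be a $c$-controlled Ricci flow on $W\times[0,T]$, with $\KC\geq-r^{-2}$ at time zero, and let $x\in W^r$. Suppose that on $\B_{g(0)}(x,r)$ a continuous function $\varphi$ satisfies $0\leq\varphi\leq c/t$, $\varphi(\cdot,0)\leq r^{-2}$, and
\[
(\partial_t-\Delta)\varphi\leq\Sc\cdot\varphi+c\varphi^2
\]
in the barrier sense. Then $\varphi(x,t)\leq Lr^{-2}$ for $t\leq\min\{T,\sigma r^2\}$.
\end{lemma}

\noindent
By \cite[Proposition 2.2]{BCRW}, the function $\ell$ satisfies this differential inequality with a dimensional constant $K_n$ in place of $c$.

\begin{lemma}[{Restarting, due to Hochard and Shi; see \cite[Proposition 4.2]{LTop}}]\label{HS}
There are $a=a(n)\in(0,1]$ and $\Lambda=\Lambda(n)$ as follows. If $(W,g)$ has $|\Rm|\leq r^{-2}$, then there is a Ricci flow starting at $g$ on $\{x:\B_g(x,r)\Subset W\}\times[0,ar^2]$, with $|\Rm|\leq\Lambda r^{-2}$.
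\end{lemma}

\begin{lemma}[{Distance estimates; \cite[Corollary 3.3]{ST1}, \cite[Lemma 3.1]{ST2}}]\label{dist}
There is $\beta=\beta(n)$ as follows. If $\B_{g(0)}(x,r)\Subset W$ and $|\Rm|\leq c/t$ on this ball, then
\[
\B_{g(t)}(x,r-\beta\sqrt{ct})\subset\B_{g(0)}(x,r).
\]
Suppose also that $\Ric\geq-\alpha$ there, that $\beta\sqrt{ct}\leq r/4$, and that $e^{\alpha t}\leq2$. Then on $\B_{g(0)}(x,r/10)$ we have
\[
d_{g(0)}-\beta\sqrt{ct}\leq d_{g(t)}\leq e^{\alpha t}d_{g(0)}\qquad\text{and}\qquad d_{g(t)}\geq\gamma\,d_{g(0)}^{\,1+2(n-1)c},
\]
where $\gamma=\gamma(n,c,r)>0$.
\end{lemma}

\begin{lemma}[{Conjugate heat kernels; \cite[Lemma 2.7, Propositions 3.12 and 5.13]{Bam}}]\label{heat}
Consider a complete Ricci flow with bounded curvature on $[s,t]$. Its conjugate heat kernel measures $\nu_{x,t;s}=u\,dV_{g(s)}$ are probability measures, and they satisfy the following.
\begin{enumerate}
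\item[(a)] The $1$-Wasserstein distance between $\nu_{x,t;s}$ and $\nu_{y,t;s}$, measured using $g(s)$, is at most $d_{g(t)}(x,y)$.
\item[(b)] There is a point $z$, called a centre, with $\int d_{g(s)}^2(z,\cdot)\,d\nu_{x,t;s}\leq H_n(t-s)$, where $H_n$ depends only on $n$.
\item[(c)] $\displaystyle\int\big(|\nabla\log u|^2+\Sc\big)\,d\nu_{x,t;s}\leq\frac n{2(t-s)}$.
\end{enumerate}
\end{lemma}

\noindent
For the passage from compact to complete flows, see \cite[Appendix A]{Bam2}.

\begin{lemma}[{Harnack inequality \cite{Bre} and strong maximum principle \cite{Ham}}]\label{harnack}
Let $g(t)$, $t\in(0,T]$, be a Ricci flow with $\KC\geq0$ on a connected manifold, and let $0<t_1<t_2\leq T$. Then $\ker\Ric_{g(t_2)}\subset\ker\Ric_{g(t_1)}$. If the flow is complete, with bounded curvature on compact time intervals, then also
\[
\Sc(x,t_1)\leq\frac{t_2}{t_1}\exp\Big(\frac{d^2_{g(t_1)}(x,y)}{2(t_2-t_1)}\Big)\Sc(y,t_2).
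\]
\end{lemma}

\section{Appendix - Results from Comparison Geometry}

We use the basic theory of \cite{BGP} freely. In particular, balls in a $k$-dimensional Alexandrov space have $\ep$-packing numbers of order $\ep^{-k}$. Also, $n$-dimensional volume is continuous under convergence of spaces of dimension at most $n$ with a common lower curvature bound.

\begin{theorem}[{Perelman \cite{Per}; see also \cite{Kap}}]\label{stab}\
\begin{enumerate}
\item[(a)] Let $Y_j\to Y$ be pointed Alexandrov spaces of the same dimension, with a common lower curvature bound. For large $j$, any given ball in $Y$ admits an open embedding into $Y_j$ which moves points by $o(1)$, and whose image contains the corresponding ball of any smaller radius. These embeddings preserve both the boundary and its complement.
\item[(b)] Every point of an Alexandrov space has a neighbourhood that is pointed homeomorphic to its tangent cone.
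\item[(c)] An Alexandrov space of curvature at least $1$ with nonempty boundary is homeomorphic to the closed cone over its space of directions at the point furthest from the boundary.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{nonneg}
Let $N^n$ be complete and noncompact, with nonnegative sectional curvature and soul $\Sigma$.
\begin{enumerate}
\item[(a)] \emph{(Sharafutdinov \cite{Sha}.)} If the sectional curvature is at most $K$, then $\inj N\geq\min\{\pi/\sqrt K,\inj\Sigma\}$, where a point has infinite injectivity radius.
\item[(b)] \emph{(Cabezas-Rivas and Wilking \cite[Theorem 5.1]{CRW}.)} If $N$ is simply connected and $\KC\geq0$, then $N$ is isometric to $\Sigma\times F$, where $F$ is diffeomorphic to a Euclidean space.
\item[(c)] \emph{(Petrunin \cite{Pet}.)} For all $x$ and $r$, we have $\int_{\B(x,r)}\Sc\,dV\leq C(n)r^{n-2}$.
\end{enumerate}
\end{theorem}

\section{Appendix - Compactness of Collapsing Ricci Flows}

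We first recall the codimension-one case of the theory of collapse with bounded curvature. See \cite{Fuk88} and \cite[Proposition 11.5]{Fuk90}. The fibration in part (b) comes from the local equivariant fibration theorem \cite[Theorem 2.6]{CFG}, applied to the frame bundles.

\begin{theorem}[Fukaya; Cheeger, Fukaya and Gromov]\label{CFGthm}
Let $(W_i,h_i)$ be $n$-manifolds, not necessarily complete, with uniform bounds on the curvature and on each of its derivatives. Suppose that they converge locally to an $(n-1)$-dimensional space $W$, with small balls in $W$ being limits of relatively compact balls in $W_i$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(a)] Near each point, $W$ is the quotient of a Riemannian $n$-ball by a pseudogroup of isometries with one-dimensional orbits. The ball is a smooth limit of pull-backs of $h_i$ by exponential maps, and the pseudogroup is the limit of the local deck transformations. Discs transverse to the orbits make $W$ a Riemannian orbifold.
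\item[(b)] For each open $\Om\Subset W$ and all large $i$, there is a Seifert fibration $f_i:\Om_i\to\Om$ which moves points by $o(1)$. The open set $\Om_i\subset W_i$ contains all points sufficiently close to any given compact subset of $\Om$.
\end{enumerate}
\end{theorem}

\noindent
The local groups are cyclic because they act freely on the circle fibres in the frame bundle.

\begin{lemma}[Compactness of collapsing flows]\label{compact}
Let $(M_i,g_i,p_i)\to(X,d,p)$ be as in Theorem \ref{main}. Suppose that $g_i(t)$ are Ricci flows on $W_i\times[0,T]$, where $W_i\subset M_i$ is open, with $g_i(0)=g_i$, $|\Rm|\leq C/t$ and $\KC\geq-\alpha$. Let $W\subset X$ be open. Suppose there is $r>0$ such that $x_i\in W_i^r$ for large $i$ whenever $x_i\to x\in W$.

Then there is $\tau\in(0,T]$ such that, after passing to a subsequence, $W$ has a smooth orbifold structure with cyclic local groups and smooth metrics $h(t)$, $t\in(0,\tau]$, with these properties.
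\begin{enumerate}
\item[(a)] Near each point, $d_{g_i(t)}\to d_{h(t)}$, and $d_{h(t)}$ is bi-H\"older to $d$.
\item[(b)] Locally, $h(t)$ is the quotient of an $n$-dimensional Ricci flow $\hat g(t)$, which is a smooth limit of pull-backs of $g_i(t)$.
\item[(c)] Part (b) of Theorem \ref{CFGthm} holds, with displacement measured by the original distance $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\tau$ so that Lemma \ref{dist} applies at scale $r$ for all $t\leq\tau$. On balls of radius $r/10$, the distances $d_{g_i(t)}$ are then bi-H\"older to $d_{g_i}$, uniformly in $i$ and $t$. The curvature bound also makes them equicontinuous in $t>0$. By Arzel\`a-Ascoli, they subconverge to local distances $d_t$ on $W$ that are bi-H\"older to $d$.

Thus $g_i(t)$ converges locally to $(W,d_t)$ through the same approximations as at time zero. The limit has the original topology of $W$, and hence has dimension $n-1$. Shi's estimates bound all derivatives of the curvature at positive times, so Theorem \ref{CFGthm} applies to $g_i(\tau)$. This gives the orbifold structure. Since the distances are uniformly bi-H\"older, it also gives (c).

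Now pull back the whole flow $g_i(t)$ by the exponential maps of $g_i(\tau)$. On each interval $[s,\tau]$ with $s>0$, the pulled-back metrics are uniformly equivalent and have uniformly bounded derivatives. So they subconverge smoothly to a Ricci flow $\hat g(t)$, $t\in(0,\tau]$, on a fixed ball.

The local deck transformations are isometries at every time, and hence so are their limits. The same transverse discs are therefore orbifold charts for all $t$. The quotient metrics $h(t)$ are smooth in these charts and locally induce $d_t$. This proves (a) and (b).
\end{proof}

\end{document}
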